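\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\begin{document}
\begin{center}
{\Large The Phase of Noisy Fronts at the Pulled--Pushed Transition:\\ Speed and Fluctuations}\\[2mm]
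Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study monostable reaction-diffusion fronts perturbed by Wright--Fisher noise of variance $1/N$, at and near the transition between pulled and pushed propagation. There the manifold of travelling waves loses its spectral gap and the noise coefficient is not differentiable, so isochronal phase reduction is unavailable. We construct a substitute for the phase and prove that it converges to an explicit L\'evy process. We also determine the almost sure speed of the front. Both results hold for every sequence of reaction terms tending to a critical one, at any rate and from either side. At the transition the speed is
\[
2-\frac{\pi^2}{4\,(\log N+2\log\log N+C+o(1))^2}
\]
with an explicit constant $C$, so the slowdown is one quarter of the Brunet--Derrida value. Near the transition, a single formula carries this logarithmic law into a power law.
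\end{abstract}

\section{Introduction}
This paper determines how demographic noise moves an invasion front that is on the border between being pulled by its leading edge and being pushed by its bulk. The model is
\begin{equation}\label{eq:SPDE}
\partial_tu=\partial_x^2u+f_N(u)+\sqrt{\frac{u(1-u)}{N}}\,\dot W,\qquad x\in\R,
\end{equation}
where $\dot W$ is space-time white noise and $N\gg1$ is a population density. The reaction term is positive on $(0,1)$, vanishes at $0$ and $1$, and has $f_N'(0)=1$.

Without noise, the slowest travelling wave has a speed $c_N^*\ge2$. It is \emph{pushed} if $c_N^*>2$. If $c_N^*=2$ it typically decays like $xe^{-x}$, and is \emph{pulled}. The two cases are separated by \emph{critical} (or pushmi-pullyu) waves, which have speed $2$ and decay like $e^{-x}$. The standard example \cite{HR} is
\begin{equation}\label{eq:HR}
f_N(u)=u(1-u)(1+b_Nu),
\end{equation}
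which is pulled for $b_N<2$, critical for $b_N=2$, and pushed for $b_N>2$.

With noise, and starting from a step function, the right edge of the support of $u$ has a deterministic almost sure speed $c_N$ \cite{MMR}. We want to find $c_N$, and to describe how the front wanders about its mean motion.

Adams \& MacLaurin \cite{AM} address such questions for general patterns by projecting the dynamics onto the manifold of patterns with the isochronal phase. Their method needs a spectral gap and a differentiable noise coefficient, and they note that it does not reach equations such as \eqref{eq:SPDE}. At the transition both requirements fail. We show that the dynamics still reduce to a Markov process on the manifold, but that this process moves by jumps.

The results are stated in Section \ref{sec:Results} and compared with earlier work in Section \ref{sec:Lit}. Section \ref{sec:Setup} gives the assumptions and describes the deterministic waves. In Section \ref{sec:Phase} we construct the phase and prove an It\^o formula for it. Section \ref{sec:Long} derives the fluctuations and the speed.

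\subsection{Results}\label{sec:Results}
Throughout, $f_N\to f$ in $C^2$, where $f$ has a critical wave $\phi(x)\sim e^{-x}$. The precise assumptions are {\bf A} and {\bf B} of Section \ref{sec:Setup}. No rate of convergence is assumed. We write $L=\log N$.

For $1\le v<c_N^*$, the \emph{cutoff wave} $U^v$ is the decreasing solution of
\[
U''+vU'+f_N(U)=0\quad\text{on }(-\infty,0),\qquad U(-\infty)=1,\quad U(0)=0.
\]
Put $\nu(v)=|(U^v)'(0)|$ and $I(v)=\int_{-\infty}^0e^{vx}U^v(x)^2\,dx$.

We also need a universal constant $\kappa>0$. The speed-two wave of the Fisher--KPP equation $\partial_tu=\partial_x^2u+u(1-u)$ has exactly one translate of the form $(\frac12\kappa x+o(1))e^{-x}$ as $x\to\infty$, and this defines $\kappa$. Define a speed $v_N$ and a time scale $T_N$ by
\begin{equation}\label{eq:match}
\kappa N\,I(v_N)=\nu(v_N),\qquad T_N=\frac{I(v_N)}{\nu(v_N)^2}.
\end{equation}
A solution exists for large $N$, and any solution may be used. Let $U$ be $U^{v_N}$, extended by zero and translated so that $U(0)=\phi(0)$.

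Finally, let $\gamma$ be Euler's constant, and let $\xi$ be the L\'evy process started at $0$ with generator
\begin{equation}\label{eq:gen}
\mathcal G\varphi(x)=\gamma\varphi'(x)+\int_0^\infty\big(\varphi(x+y)-\varphi(x)-y\varphi'(x)\big)\frac{e^y\,dy}{(e^y-1)^2}.
\end{equation}
Thus $\E\xi_1=\gamma$, and for $j\ge2$ the $j$th cumulant of $\xi_1$ is $j!\sum_{i\ge1}i^{-j}$.

\begin{main}\label{thm:A}
Start \eqref{eq:SPDE} from $U$, and let $Y_N(t)=\sup\{x:u(t,x)\ge\phi(0)\}$. For each $t_0>0$ there are deterministic sets $\cT_N\subset[0,t_0]$, with Lebesgue measure tending to $t_0$, such that the following holds. If $t_i^N\in\cT_N$ and $t_i^N\to t_i$ for $i=1,\dots,j$, then
\[
\big(Y_N(T_Nt_i^N)-v_NT_Nt_i^N\big)_{i\le j}\ \Longrightarrow\ (\xi_{t_i})_{i\le j}.
\]
At these times the profile $u(\cdot,Y_N+x)$ converges in probability to $\phi(x)$, uniformly on each half-line $x\ge-M$.
\end{main}

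In the second theorem, time tends to infinity before $N$ does.

\begin{main}\label{thm:B}
As $N\to\infty$,
\[
c_N=v_N+\frac{\gamma+o(1)}{T_N}.
\]
\end{main}

To evaluate \eqref{eq:match}, extend $f_N$ to be odd. Let $\phi_N$ be the solution of the speed-two wave equation for $f_N$ that decreases from $\phi_N(-\infty)=1$ to $\phi_N(0)=\phi(0)$. The signed distance $\beta_N$ to the transition is defined by
\[
\phi_N(x)=\mathrm{const}\cdot(1-\beta_Nx+o(1))\,e^{-x},\qquad x\to\infty.
\]
It tends to zero. For \eqref{eq:HR} it equals $(b_N-2)/4+O((b_N-2)^2)$. For $k\in\R$, let $\theta(k)$ be the real or imaginary solution of $\theta\cot\theta=k$ with $\theta^2<\pi^2$.

\begin{maincor}\label{cor:C}
\begin{enumerate}
\item[(i)] \emph{At the transition.} If $f_N=f$, then $T_N\sim2L^3/\pi^2$ and
\[
c_N=2-\frac{\pi^2}{4\big(L+2\log L+\log(\kappa/\pi)+\gamma+\mu_f+o(1)\big)^2},
\]
where $\mu_f=\int_\R\big(e^{2x}\phi'^2+e^x\phi'-\frac12(x+x^2)e^x(f(\phi)-\phi)\big)dx$. For \eqref{eq:HR}, $\mu_f=-4/3$.
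\item[(ii)] \emph{The critical window and the pulled side.} Suppose $\limsup\beta_NL<\infty$. Put $L_N=L+2\log L+\log(1+|\beta_N|L)$ and $\theta_N=\theta(\beta_NL_N)$. Then
\[
c_N=2-\frac{\theta_N^2}{L_N^2}+O(L^{-3}),\qquad T_N\sim L^3\int_0^1\frac{\sin^2(\theta_Ny)}{\theta_N^2}\,dy.
\]
\item[(iii)] \emph{The pushed side.} Suppose $\beta_NL\to\infty$. Then $c_N^*>2$. If $\alpha_N>1$ is the ratio of the roots of $z^2-c_N^*z+1$, then
\[
c_N^*-c_N\sim(\alpha_N-1)^2N^{1-\alpha_N},\qquad T_N\sim(\alpha_N-1)^{-3}N^{\alpha_N-1}.
\]
\end{enumerate}
\end{maincor}

Noise therefore spreads the transition over a window of width $1/\log N$. Across the window, the Brunet--Derrida coefficient $\pi^2$ is replaced by $\theta_N^2$. Between the pulled side and the window, the coefficient of $\log\log N$ in $L_N$ falls from $3$ to $2$. The limiting fluctuation process is the same throughout. The initial profile and the exceptional times in Theorem \ref{thm:A} are restrictions of our method; Theorem \ref{thm:B} has neither.

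\subsection{Literature}\label{sec:Lit}
Brunet \& Derrida \cite{BD} predicted that noise slows a pulled front by $\pi^2/L^2$. Mueller, Mytnik, \& Quastel \cite{MMQ} proved this, with error $O(L^{-3}\log L)$, under the KPP condition $f(u)\le u$. That condition excludes critical waves. We take from their work the cutoff wave and the idea of restarting comparison solutions at stopping times.

For pulled fronts, Brunet, Derrida, Mueller, \& Munier \cite{BDMM} predicted the effective length $L+3\log L$ and the cumulants of $\xi$. Maillard \cite{Ma} obtained this L\'evy process for branching Brownian motion with selection, building on Berestycki, Berestycki, \& Schweinsberg \cite{BBS}. The end $\beta_NL\to-\infty$ of Corollary \ref{cor:C} matches these predictions.

Birzu, Hallatschek, \& Korolev \cite{BHK} divided pushed fronts into a semi-pushed class, with time scale $N^{\alpha-1}$, and a fully pushed class. Corollary \ref{cor:C}(iii) matches the first of these. Tourniaire \cite{To} found semi-pushed behaviour in a branching particle model. For \eqref{eq:SPDE} itself, Etheridge, Forien, Hughes, \& Penington \cite{EFHP} proved that the phase of a fully pushed front converges to a Brownian motion with drift. Like \cite{AM}, they work with a spectral gap.

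The deterministic transition is studied in \cite{AHR,AHS,Gi}. Derrida \cite{De} computed crossover functions in an exactly solvable model, including one for the effect of a deterministic cutoff. We know of no earlier rigorous result on the speed correction or the fluctuations of \eqref{eq:SPDE} at the transition.

Our proof combines two tools. The first is to test $u$ against a travelling wave of the log-Laplace equation of super-Brownian motion. This is close to the self-duality of Horridge \& Tribe \cite{HT} and to the tuned models of Hallatschek \cite{Ha}. The second is the weighted energy of Fife \& McLeod \cite{FM}, bounded below by completing a square with the shape defect of An, Henderson, \& Ryzhik \cite{AHR}. The main new step is to bound the total dissipation of this energy by the quadratic variation of the phase. That bound takes the place of a spectral gap.

\section{Setup}\label{sec:Setup}
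We impose the following assumptions.
\begin{enumerate}
\item[{\bf A.}] $f\in C^2[0,1]$ is positive on $(0,1)$, with $f(0)=f(1)=0$, $f'(0)=1$ and $f'(1)<0$. The equation $\phi''+2\phi'+f(\phi)=0$ has a decreasing solution with $\phi(-\infty)=1$ and $e^x\phi(x)\to1$ as $x\to\infty$.
\item[{\bf B.}] $f_N\to f$ in $C^2[0,1]$, with $f_N(0)=f_N(1)=0$ and $f_N'(0)=1$.
\end{enumerate}
We extend $f_N$ linearly above $1$, and then as an odd function. Put $n(u)=f_N(u)-u$. Both $n$ and $n'$ are Lipschitz, and $|n(u)|\le Cu^2$. For large $N$ we have $f_N(u)\ge cu(1-u)$ on $[0,1]$.

Our state space consists of the measurable functions $u:\R\to[0,1]$ such that $\int_0^\infty e^{px}u\,dx<\infty$ for all $p$, and either $u$ or $1-u$ is integrable at $-\infty$. We use three standard facts.
\begin{itemize}
\item Equation \eqref{eq:SPDE} has a solution in this space \cite{Sh94}, continuous for $t>0$. It is unique in law, and hence strong Markov. Uniqueness follows from the case $f_N=0$ \cite{Sh88} by Girsanov's theorem, as in \cite[Section 2]{MMR}, because $\int_0^t\!\int u(1-u)<\infty$.
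\item Solutions with ordered initial data can be coupled to remain ordered \cite[Section 1]{MMQ}. So raising, or lowering, the solution at stopping times gives a stochastically larger, or smaller, process.
\item If $u_0=\one_{x\le0}$, then $t^{-1}\sup\{x:u(t,x)>0\}$ converges almost surely to a constant $c_N$ \cite[Theorem 1.1]{MMR}.
\end{itemize}

All statements below are for large $N$. We write $\ip\cdot\cdot$ and $\|\cdot\|$ for the pairing and the norm of $L^2(\R)$. A quantity is \emph{negligible} if it is $O(N^{-c})$ for some $c>0$. We fix a smooth nondecreasing function $\vartheta$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. We write $U_a=U(\cdot-a)$.

\subsection{The Cutoff Wave}
Write $v=v_N$, $T=T_N$ and $\nu=\nu(v)$. Let $\ell$ be the first zero of $U$, and put
\[
\lambda=v/2,\qquad \omega^2=1-\lambda^2,\qquad\eps=|\omega|,\qquad S(x)=\frac{\sin\omega x}{\omega}.
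\]
The number $\omega^2$ may have either sign. Set
\[
W=e^{\lambda x}U,\qquad\sigma=\nu e^{\lambda\ell},\qquad g(x)=\sigma S(\ell-x),\qquad m=\|W\|^2 .
\]
Then \eqref{eq:match} reads
\begin{equation}\label{eq:match2}
\kappa Ne^{-\lambda\ell}=\sigma/m,\qquad T=m/\sigma^2 .
\end{equation}
The length over which the front relaxes is $R=10^{-3}\min\{\ell,1/\eps\}$. We put $A=g(R)$.

\begin{lemma}\label{lem:wave}
Equation \eqref{eq:match} has a solution. For any choice of solutions, $v\to2$, $\ell\sim L$, $R\to\infty$, and $U\to\phi$ locally uniformly. On $[0,\ell]$ we have $cU\le-U'$, $U\le Ce^{-0.9x}$ and
\begin{equation}\label{eq:Wg}
|\partial_x^j(W-g)|\le Ce^{-0.7x}\quad(j\le2),\qquad g(0)\to1,\qquad g'(0)\to0 .
\end{equation}
Moreover $c\le A=o(R)$, and
\begin{gather}
g\asymp1+Ax/R\ \text{ on }[0,R],\qquad g\asymp Ae^{-\eps x}\min\{1,(\ell-x)/R\}\ \text{ on }[R/4,\ell],\label{eq:g}\\
m\asymp A^2R,\qquad\sigma\asymp Ae^{-\eps\ell}/R,\qquad T\asymp R^3e^{2\eps\ell}.\label{eq:sizes}
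\end{gather}
Finally, $|g'/g|\le o(1)+C/(\ell-x)$ on $[0,\ell)$, and $|g'/g|\le C/R$ on $[R/4,\ell/2]$.
\end{lemma}

In particular $\ell R=o(T)$, and $T$, $m$ and $1/\sigma$ are all $N^{o(1)}$. Multiplying a negligible quantity by any of them leaves it negligible.

\begin{proof}
Since $f_N/f\to1$ uniformly on $(0,1)$, we have $c_N^*\to2$. Consider first any speeds $v\to2$ with $v<c_N^*$. Continuous dependence gives $U\to\phi$ and $\ell\to\infty$. The function $p=-U'/U$ solves $p'=(p-\lambda)^2+\omega^2+O(U)$. It exceeds $0.95$ at a fixed large point, and cannot afterwards cross $0.9$. This proves the bounds on $U$.

Next, $W''+\omega^2W=-e^{\lambda x}n(U)$, so
\[
W(x)-g(x)=-\int_x^\ell S(y-x)e^{\lambda y}n(U(y))\,dy .
\]
The same formula holds for $\phi$, with $\ell=\infty$ and $g=1$. Dominated convergence gives \eqref{eq:Wg}.

Suppose $g$ had a first zero $x'$ in $(0,\ell)$. Then $\omega$ would be real and $x'\to\infty$. Concavity of $g$ on $[0,x']$ would give $g'(x')\le-c/x'$, and so $g(x'+1)\le-c/x'$. This contradicts \eqref{eq:Wg} and $W>0$. Hence $\omega\ell<\pi$ whenever $\omega$ is real. The remaining bounds on $g$ now follow from $g=\sigma S(\ell-\cdot)$, by treating $\eps\ell\le4$ and $\eps\ell>4$ separately, and from $g(x)S(R)=g(0)S(R-x)+AS(x)$.

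These bounds give $I/\nu=me^{-\lambda\ell}/\sigma=e^{-(1+o(1))\ell}$. For fixed $N$, $\ell\to\infty$ as $v\uparrow c_N^*$. On $[1,2-\delta]$, the ratio $I/\nu$ is bounded below uniformly in $N$. So \eqref{eq:match} has a solution, and all solutions satisfy $v\to2$ and $\ell\sim L$.
\end{proof}

\subsection{The Dual Wave}
Let $\cD=\partial_x^2-v\partial_x+1$. Let $H$ solve $\cD H=H^2/2$ on $\R$ and increase to $2$ at $+\infty$. For $v=2$, $H(-x)/2$ is the Fisher--KPP wave. For $v$ near $2$, the origin of the phase plane is a source with eigenvalues near $1$, so $|H|\le Ce^{0.9x}$ for $x\le0$. Variation of constants shows that, after a translation,
\[
e^{-\lambda x}H(x)=-\kappa_vS(x)+O(e^{0.7x})\quad(x\le0),\qquad\kappa_v\to\kappa .
\]
Define the test functions
\[
h_a(x)=NH(x-\ell-a),\qquad\bar h_a(x)=h_a(x)+Ne^{x-\ell-a}\vartheta(x-\ell-a),\qquad\bar h=\bar h_0 .
\]
For bounded $a$ they are positive on $[0,\infty)$, where
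\begin{equation}\label{eq:Dh}
\cD h_a=\frac{h_a^2}{2N},\qquad|\cD\bar h_a|\le C_*\frac{\bar h_a^2}{N}.
\end{equation}
By \eqref{eq:match2}, for $x\le\ell$,
\begin{equation}\label{eq:h0}
h_a=h_a^0+O\Big(\frac\sigma m e^{\lambda x}e^{0.7(x-\ell)}\Big),\qquad h_a^0(x)=\frac{\kappa_v}{\kappa m}e^{\lambda(x-a)}g(x-a),\qquad\cD h^0_a=0 .
\end{equation}
So $\hat g=me^{-\lambda x}h_0$ satisfies $\hat g\asymp g+\sigma$ on $[0,\ell]$, and $\hat g\asymp\sigma e^{-\lambda(x-\ell)}$ on $[\ell,\infty)$. It solves $\hat g''+(\omega^2-P)\hat g=0$ on $(0,\infty)$, where $P=\one_{x>0}h_0/(2N)$. For each fixed $a\ge0$ and large $N$,
\begin{equation}\label{eq:shift}
ce^{a/2}\bar h_a\le\bar h\le Ce^{2a}\bar h_a\quad\text{on }[0,\infty),
\end{equation}
with constants independent of $a$. We put
\[
Z^a=\ip{\vartheta h_a}{u},\qquad\bar Z^a=\ip{\vartheta\bar h_a}{u},\qquad Q^a=\frac1N\ip{\vartheta\bar h_a^2}{u},\qquad Z=\bar Z^0,\qquad Q=Q^0 .
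\]
Since $Z(U_X)\to e^X$, the functional $\log Z$ will play the role of the isochronal phase.

We will need a class of initial data that can be recovered when the process is restarted. Let $x_1=\ell/20$, $x_2=\ell/10$ and $q=N^{-1/3}$. Define $D\asymp L$ by $U(-D)=1-q$, and put
\[
r(x)=\max\Big\{1,\min\Big\{\frac R8,\frac{x_2-x}2\Big\}\Big\},\qquad B=\frac1{r\bar h},\qquad\varpi(x)=qe^{-x/1000}.
\]
Note that $B\asymp U$ on $[R/4,4R]$.

\begin{Def}
A profile $u_0$ is \emph{admissible} if $u_0=U$ on $[-D,3R]$, $Z(u_0)\le K_0$, and $u_0\le K_0B+\varpi$ on $[3R,\infty)$. Here $K_0$ is a fixed constant, so large that $U$ satisfies these conditions with $K_0/2$.
\end{Def}
The smallest admissible profile is $u^\flat=U\one_{[-D,3R]}$. It has $Z(u^\flat)\ge c$. We write $u^\flat_a=u^\flat(\cdot-a)$.

\section{The Phase \& an It\^o Formula}\label{sec:Phase}
From now on we work in the frame moving at speed $v$, unless stated otherwise. Thus
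\[
\partial_tu=u_{xx}+vu_x+f_N(u)+\dot{\mathsf M},
\]
where $\mathsf M$ is a martingale measure with intensity $N^{-1}u(1-u)\,dx\,dt$. In this section $u_0$ is admissible, $t_0$ is fixed, and all estimates are uniform in $u_0$. We first obtain pointwise bounds. We then subtract the response to the noise, which leaves a forced gradient flow. Its dissipation controls the errors in the It\^o formula, Theorem \ref{thm:Ito}.

\subsection{Pointwise Bounds}
Let $z$ solve $\partial_tz=z_{xx}+vz_x-z+\dot{\mathsf M}$ with $z(0)=0$. Let $z_1$ solve the same equation with noise $\one_{x\le x_2}\dot{\mathsf M}$ and initial value $(u_0-U)\one_{x<-D}$. For a small fixed $c_0>0$, consider the bounds
\begin{gather}
|z|\le N^{-2/5}\quad\text{on }[-N,N],\label{eq:n1}\\
\begin{gathered}
|z|\le N^{-2/5}e^{-x/1000}\ \text{ on }[0,\infty),\qquad|z_1|\le N^{-2/5}+e^{-\lambda(x+D)}\ \text{ on }[-N,N],\\
\int_0^t\|e^{\lambda x}z_1(s)\|^2ds\le N^{-c_0}.
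\end{gathered}\label{eq:n2}
\end{gather}

\begin{lemma}\label{lem:noise}
For any initial profile, \eqref{eq:n1} holds for all $t\le N$ with probability at least $1-N^{-10}$. For fixed $K$, with probability tending to one, \eqref{eq:n2} holds until time $t_0T$ or until $Z$ reaches $K$.
\end{lemma}
\begin{proof}
Let $G$ be the kernel of the equation for $z$, and let $\mathfrak d=|x-x'|+|t-t'|^{1/2}\le2$. The corresponding increment of $G$ has squared space-time $L^2$ norm at most $C\mathfrak d$. Burkholder's inequality bounds the $2p$th moment of the increment of $z$ by $C_pN^{-p}\mathfrak d^p$.

Suppose now that the noise is stopped when $\int e^yu\,dy$ reaches a level $Y$. Since $u\le1$, Cauchy--Schwarz gives $\iint G^2u\le CY^{1/2}e^{-x/2}$. Hence
\begin{equation}\label{eq:mom}
\E|z(t,x)-z(t',x')|^{2p}\le C_pN^{-p}\mathfrak d^{p-1}Y^{1/2}e^{-x/2}.
\end{equation}
Both bounds also hold for $z(t,x)$ itself, with $\mathfrak d=1$. While $Z\le K$ we may take $Y=N$. Apply Kolmogorov's criterion with $p=100$ on unit cells, and sum over the cells. This gives the bounds on $z$ and on the stochastic part of $z_1$. The deterministic part of $z_1$ is at most $e^{-\lambda(x+D)}$, by comparison. Finally, $\E\|e^{\lambda x}z_1\|^2\le C(e^{vx_2}/N+e^{-vD})$, which is negligible.
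\end{proof}

We use the local maximum estimate for the heat equation in the following form. Suppose $p\ge0$ and $p_t\le p_{yy}+Cr^{-2}p+b$ for $|y-x|\le r$ and times in $[(t-r^2)_+,t]$. Then
\begin{equation}\label{eq:locmax}
p(t,x)\le C\Big(\frac1r\sup_s\int_{x-r}^{x+r}p(s,y)\,dy+r^2b+\one_{t<r^2}\sup_{|y-x|\le r}p(0,y)\Big).
\end{equation}

\begin{lemma}\label{lem:point}
Fix $K\ge2$. Suppose that \eqref{eq:n1}, \eqref{eq:n2} and $Z\le K$ hold on $[(t-R^2)_+,t]$. Then $u(t)\le C(KB+\varpi)$ on $[R/2,\infty)$, with $C$ independent of $K$.
\end{lemma}
\begin{proof}
The function $p=e^{\lambda(y-x)}(u-z)$ satisfies
\[
p_t=p_{yy}+\big(\omega^2+n(u)/u\big)p+O(e^{\lambda(y-x)}|z|).
\]
Apply \eqref{eq:locmax} to $p_+$ with $r=1$. This gives $u\le C(K/\bar h+\varpi)\le R^{-2}$ on $[R/4,\infty)$, so the potential there is $O(R^{-2})$. Now apply \eqref{eq:locmax} with $r=r(x)$. Both $e^{-\lambda y}\bar h(y)$ and $r(y)$ vary by bounded factors on $|y-x|\le r(x)$. If $r(x)>1$, then $x\le x_2$, so $B(x)\ge N^{-1/9}$, while $r^2e^{\lambda r}\le N^{1/1000}$. In that case $B$ absorbs the terms coming from $z$ and $\varpi$.
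\end{proof}

The next lemma introduces the relaxation time $\Lambda=C_1\ell R=o(T)$.

\begin{lemma}\label{lem:bar}
There are constants $M_0$, $C_1$, $C$ and $C^{(j)}$ with the following properties. Let $a$ be bounded, let $j$ be fixed, and let $t_1\le t\le CT$. Suppose \eqref{eq:n1} holds up to time $t$.
\begin{enumerate}
\item[(i)] Suppose $u(t_1)\le U_a$ on $[a-M_0,R]$, and $u(s,R)\le U_a(R)$ for $s\in[t_1,t]$. Suppose also that either $t\ge t_1+\Lambda$, or $u(t_1)\le U_a$ on $[a-D,R]$. Then $u(t)\le U_{a+C}$ on $[a+C-D,R]$.
\item[(ii)] If $u(t_1)\ge U_a$ on $[a-M_0,R]$ and $\Lambda\le t-t_1\le j\Lambda$, then $u(t)\ge u^\flat_{a-C^{(j)}}$.
\item[(iii)] If $u(t_1)\ge U_a$ on $[a-D,R]$ and $t-t_1\le j\Lambda$, then $u(t)\ge U_{a-C^{(j)}}-o(1)$ on $[-D/2,0]$.
\end{enumerate}
The constants do not depend on $a$, and $CT$ may be any fixed multiple of $T$.
\end{lemma}
\begin{proof}
Take $t_1=0$, and put $\cN[p]=p_t-p_{xx}-vp_x-f_N(p)$. By \eqref{eq:n1}, $|\cN[u-z]|\le CN^{-2/5}$. We compare $u-z$ with barriers of Fife--McLeod type.

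Fix $\delta_0>0$ such that $f_N'\le-c$ on $[1-\delta_0,\infty)$. Fix $M$ such that $U\ge1-\delta_0/2$ and $f_N(U)\le\delta_0/100$ on $(-\infty,-M]$. For a shift $Y(t)$ with $Y(0)=a$, put
\[
\mathfrak b(t,x)=\beta e^{-t/4}e^{-(x-Y)}\vartheta(Y-x-M).
\]
Here $\beta=e^{-M_0}$ or $\beta=e^{-D}$, according to the interval in the hypothesis. Then $\mathfrak b(0,\cdot)\ge1$ to the left of that interval. If $|\dot Y|\le1/8$, then $\mathfrak b_t-\mathfrak b_{xx}-v\mathfrak b_x\ge\mathfrak b/2$ for $x-Y\le-M-1$. We also use that $|U_Y'|\ge N^{-1/15}$ on $[Y-M-1,x_1]$.

\emph{Upper barrier.} On $[-N,R]$ take
\[
p=U_Y+2q+\mathfrak b,\qquad\dot Y=N^{-1/4}+C\beta e^{-t/4}.
\]
If the hypothesis holds on $[a-D,R]$, take $\beta=0$ instead. This is allowed because $U_a+q\ge1$ to the left of $a-D$. We have
\[
\cN[p]=\dot Y|U_Y'|-\big(f_N(p)-f_N(U_Y)\big)+\mathfrak b_t-\mathfrak b_{xx}-v\mathfrak b_x .
\]
For $x-Y\le-M-1$ this is at least $cq$. Elsewhere, the terms after the first are $O(q+\beta e^{-t/4}\one_{x-Y\le-M})$, and the first term dominates them if $C$ is large. We then choose $M_0$ so that $\dot Y\le1/8$. Hence $u-z\le p$.

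The total shift is bounded, and $\mathfrak b=o(q)$ on $[-2D,\infty)$ for $t\ge\Lambda$. Since $1-U$ decays exponentially at $-\infty$ and equals $q$ at $-D$, a further bounded shift absorbs the error $O(q)$. This proves (i).

\emph{Lower barrier.} We use a nondecreasing smooth function $\Theta$ on $(-\infty,x_*]$, with $\Theta=0$ on $(-\infty,R/2]$ and $\Theta(R)=1$. On $[3R/4,x_*]$ it is chosen as follows.
\begin{itemize}
\item If $\eps\ell>4$, take $x_*=x_1$ and $\Theta=e^{\eps(x-R)}$. Here $W'/W\le-\eps+o(\eps)$.
\item If $\eps\ell\le4$, take $x_*=5R$ and $\Theta$ proportional to $1-e^{-Cx/R}$, with $C$ large. Here $|W'/W|\le C/R$.
\end{itemize}
On $[R/2,3R/4]$ we interpolate, with $R|\Theta'|+R^2|\Theta''|\le C$. In both cases there is $c_1>0$ such that $\Theta(3R/4)\le1-c_1$, $\Theta(4R)\le(1-c_1)\Theta(x_*)$, and
\[
\Theta''+2\frac{W'}{W}(x-Y)\,\Theta'\le-2c_1R^{-2}\Theta\quad\text{on }[3R/4,x_*].
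\]
Put $k(t)=\max\{e^{-c_1t/R^2},1/\Theta(x_*)\}$ and $V=1-k\Theta$. On $[-N,x_*]$ take
\[
p=VU_Y-N^{-3/8}-\mathfrak b,\qquad\dot Y=-N^{-1/4}-C\beta e^{-t/4}-Ck/R^2 .
\]
The total shift up to time $j\Lambda$ is bounded, since $\ell/(R\,\Theta(x_*))\le C$. The barrier lies below $u-z$ initially and at both ends. At a first contact point $p\ge-N^{-2/5}$, so $V\in[0,1]$ there. We show that $\cN[p]\le-cN^{-3/8}$ at such a point, which is a contradiction. We have
\[
\cN[VU_Y]=V\dot Y|U_Y'|+U_Y\Big(-\dot k\Theta+k\Theta''+2k\frac{W'}{W}(x-Y)\Theta'+O(U_Yk\Theta)\Big).
\]
For $x\ge3R/4$ this is at most $-cU_Y(VN^{-1/4}+(1-V)R^{-2})\le-cq$.

On $[Y-M-1,3R/4]$ we have $V\ge c_1$. There the three terms of $\dot Y$ dominate the errors coming from $N^{-3/8}$, $\mathfrak b$ and $\Theta$, respectively.

For $x-Y\le-M-1$ we have $\cN[p]\le f_N(U_Y)-f_N(p)-\mathfrak b/2$. If $p\ge1-\delta_0$, this is at most $-cN^{-3/8}$. Otherwise $\mathfrak b\ge\delta_0/3$, and it is at most $-\delta_0/10$.

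So $u-z\ge p$, which gives (iii). If $C_1$ is large, then $V\ge c_1$ for $x\le4R$ and $t\ge\Lambda$. A bounded shift absorbs this factor and the errors $o(q)$, which gives (ii).
\end{proof}

\begin{cor}\label{cor:dom}
Suppose \eqref{eq:n1}, \eqref{eq:n2} and $Z\le K$ hold on $[0,t]$, where $K\ge2$ and $t\le t_0T$. For each fixed $a\ge C\log K$, the profile $u(t,\cdot+a)$ lies below an admissible profile.
\end{cor}
\begin{proof}
Lemma \ref{lem:point} gives $u\le CKU$ on $[R,4R]$. With Lemma \ref{lem:bar}(i), this gives $u(t,\cdot+a)\le U$ on $[-D,3R]$. The conditions on $[3R,\infty)$ follow from Lemma \ref{lem:point}, \eqref{eq:shift}, and $r(x)\le(1+a)r(x+a)$.
\end{proof}

\subsection{Reduction to a Gradient Flow}
Let $\zeta$ solve, on $(R/2,\infty)$ with zero boundary value,
\[
\partial_t\zeta=\zeta_{xx}+(\omega^2-P)\zeta+\one_{x>x_2}e^{\lambda x}\big(Pu+n(u)+\dot{\mathsf M}\big),\qquad\zeta(0)=e^{\lambda x}(u_0-U)\one_{x>3R}.
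\]
This is the linear response to events near the tip. Put $\chi(x)=\vartheta(x/R-1)$, and measure $\zeta$ by
\begin{gather*}
\zeta_t^*=\frac1A\Big(\sup_{[R,x_1]}e^{-x/R}|\zeta|+R\sup_{[R,2R]}|\zeta_x|\Big),\qquad\cC_t=\frac1m\int_R^\ell\hat g\chi\zeta\,dx,\\
\Gamma_t=\sup_{s\le t}(\zeta_s^*)^2+\int_0^t\Big(\frac{(\zeta_s^*)^2}{R^2}+\frac{\cC_s^2}{\Lambda}\Big)ds .
\end{gather*}

\begin{Def}\label{def:tau}
Fix large thresholds $K,K_1,K_2,K_3$. Let $\tau$ be the minimum of $t_0T$ and the first time at which
\[
Z_t\notin(1/K_1,K),\quad\text{or}\quad\int_0^tQ_s\,ds\ge K_2,\quad\text{or}\quad\Gamma_t\ge K_3,\quad\text{or \eqref{eq:n1} or \eqref{eq:n2} fails.}
\]
\end{Def}
By Lemma \ref{lem:point}, for $t\le\tau$ the quantity $\sup_{x\ge x_1-1}u$ is negligible. Hence so is $\ip{\bar h\one_{x\ge x_1-1}}{u^2}$.

\begin{lemma}\label{lem:Gamma}
$\pr(\Gamma_\tau\ge K_3)\le C(1+K_2^2)/K_3$.
\end{lemma}
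\begin{proof}
Let $G_t(x,y)$ be the kernel of the equation for $\zeta$. Since $\hat g$ is a positive stationary solution, $\int\hat g(x)G_t(x,y)\,dx\le\hat g(y)$. By \eqref{eq:g}, for $x\le\ell$,
\begin{equation}\label{eq:green}
\int_0^\infty G_t(x,y)\,dt\le\hat g(x)\hat g(y)\int_{R/2}^{x\wedge y}\hat g^{-2}\le CR\,\frac{\hat g(y)}{\hat g(x)} .
\end{equation}
Divide $[0,\infty)\times[R,x_1]$ into cells of size $R^2\times R$, and rescale each to unit size. For $y>x_2$, the function $G_\cdot(\cdot,y)$ is a nonnegative solution on $(R/2,x_2)$ with zero initial value. Interior estimates bound its $C^3$ norm on a cell by its average over a slightly larger cell. By \eqref{eq:green}, the sum of these norms over the column of cells at $x$ is at most
\[
\frac{C\hat g(y)}{R\,\hat g(x)}\le CAe^{\eps x}\,\frac{\hat g(y)}m .
\]
The square root of the sum of their squares obeys the same bound.

Stop all the sources at $\tau$. Let $\zeta^{(j)}$ be the supremum of $\zeta^*$ over $[jR^2,(j+1)R^2]$. Recall that $e^{\lambda y}\hat g/m=h_0$. Since $\eps R\le10^{-3}$, the weight $e^{-x/R}$ makes the sum over columns converge. We treat the three parts of $\zeta$ in turn.
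\begin{itemize}
\item For the stochastic part, It\^o's isometry and the embedding $H^3\subset C^1$ on each cell give $\E\sum_j(\zeta^{(j)})^2\le C\,\E\int_0^\tau Q\le CK_2$.
\item For the drift, $\sum_j\zeta^{(j)}\le C\int_0^\tau\ip{h_0\one_{x>x_2}}{Pu+|n(u)|}\le C(K_2+1)$.
\item For the initial value, we have $\ip{\hat g}{|\zeta(0)|}\le Cm$, so the same interior estimate gives $\sum_{j\ge1}\zeta^{(j)}\le C$. Also $|\zeta(0)|\le CAe^{\eps x}$ on $[3R,x_1+R]$, and $\zeta(0)=0$ on $[R/2,3R]$. So \eqref{eq:locmax} and the interior gradient estimate give $\zeta^{(0)}\le C$.
\end{itemize}

The kernel of $\cC_t$ is $k_t(y)=m^{-1}\int_R^\ell\hat g\chi G_t(x,y)\,dx$. It satisfies $0\le k_t\le\hat g/m$, and $\int k_t\,dt\le C\Lambda\hat g/m$ by \eqref{eq:green}. Hence $\int k_t^2\,dt\le C\Lambda(\hat g/m)^2$. It\^o's isometry and Minkowski's inequality give $\E\int\cC_t^2dt\le C\Lambda(1+K_2^2)$. Markov's inequality finishes the proof.
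\end{proof}

For the rest of this section, constants and $o(1)$ terms may depend on the thresholds and on $t_0$. They are deterministic, and uniform in $t\le\tau$. Put
\[
\hat u=u-z_1,\qquad w=e^{\lambda x}\hat u-\chi\zeta,\qquad\tilde u=e^{-\lambda x}w .
\]
The noise cancels in the equation for $w$. We find $w(0)=W$ and
\begin{equation}\label{eq:w}
\partial_tw=w_{xx}+(\omega^2-P)w+\one_{x<x_1}e^{\lambda x}n(\tilde u)+F,
\end{equation}
where
\begin{align*}
F={}&2\chi'\zeta_x+\chi''\zeta+\one_{x<x_1}e^{\lambda x}\big(n(u)-n(\tilde u)\big)\\
&+e^{\lambda x}\big(\one_{x_1\le x\le x_2}n(u)+\one_{x\le x_2}Pu+(2-P)z_1\big).
\end{align*}
For a small fixed $c_2>0$, define
\[
d_t=\|\partial_tw\|+\|F\|+\|e^{\lambda x}z_1\|+N^{-c_2},\qquad\bar d_t=R^2m^{-1/2}d_t .
\]

\begin{lemma}\label{lem:energy}
$\int_0^\tau d_t^2\,dt\le Cm/R^2$. Equivalently, $\int_0^\tau\bar d_t^{\,2}dt\le CR^2$.
\end{lemma}
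\begin{proof}
Lemma \ref{lem:point} and $\Gamma\le K_3$ give
\begin{equation}\label{eq:decay}
u+|\hat u|+|\tilde u|\le e^{-0.8x}\quad\text{on }[R,x_1].
\end{equation}
Up to terms that are negligible in $L^2([0,\tau]\times\R)$, it follows that $\|F\|\le CAR^{-3/2}\zeta^*_t$. Hence $\int_0^\tau\|F\|^2\le CA^2/R\le Cm/R^2$.

Equation \eqref{eq:w} is the $L^2$ gradient flow, forced by $F$, of
\[
\cE(w)=\int\Big(\tfrac12w_x^2+\tfrac12(P-\omega^2)w^2-\one_{x<x_1}e^{vx}\int_0^{e^{-\lambda x}w}n\Big)dx .
\]
Its nonlinearity is Lipschitz and $W\in H^1$. So $w\in H^1_tL^2_x\cap L^2_tH^2_x$, and
\[
\int_0^\tau\|\partial_tw\|^2dt\le\int_0^\tau\|F\|^2dt+2\cE(W)-2\cE(w(\tau)).
\]
Since $\sigma^2=m/T\le Cm/R^2$, it suffices to show that $\cE(W)\le C\sigma^2$ and $\cE(w(\tau))\ge-C\sigma^2$.

For $p$ vanishing on $[\ell,\infty)$, put $\cE_0(p)=\int e^{vx}(\frac12p_x^2-\int_0^pf_N)\,dx$. This is $\cE(e^{\lambda x}p)$ with $P$ and the indicator removed. Replacing $p$ by $\min\{|p|,1\}$ does not increase $\cE_0$. Define $\eta$ on $[0,1]$ by $\eta(U)=-U'$. Then $\eta\eta'-v\eta+f_N=0$ and $\eta(0)=\nu$, so
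\[
-\int_0^pf_N=\tfrac12\eta(p)^2-\tfrac12\nu^2-v\int_0^p\eta .
\]
For $0\le p\le1$, integrating the last term by parts in $x$ gives
\begin{equation}\label{eq:square}
\cE_0(p)=\frac12\int_{-\infty}^\ell e^{vx}\big(p_x+\eta(p)\big)^2dx-\frac{\sigma^2}{2v}\ \ge\ -\frac{\sigma^2}{2v}=\cE_0(U).
\end{equation}
Since $\int PW^2\le C\sigma^2$ and the cubic term on $[x_1,\ell]$ is negligible, $\cE(W)\le C\sigma^2$.

For the lower bound, expand $\int_{x_1}^\infty(w_x-w\hat g'/\hat g)^2\ge0$ to get
\[
\int_{x_1}^\infty\big(w_x^2+(P-\omega^2)w^2\big)dx\ge-\frac{\hat g'}{\hat g}(x_1)\,w(x_1)^2 .
\]
Let $w^\circ$ equal $w$ on $(-\infty,x_1]$, equal $w(x_1)g/g(x_1)$ on $[x_1,\ell]$, and vanish beyond $\ell$. For $w^\circ$ the last display is an equality, with $P=0$ and with $g$ in place of $\hat g$. By \eqref{eq:h0}, the two logarithmic derivatives at $x_1$ differ negligibly. Also $|w(x_1)|\le N^{o(1)}$, by Lemma \ref{lem:point} and $\Gamma\le K_3$. Since $P\ge0$, it follows that $\cE(w)\ge\cE_0(e^{-\lambda x}w^\circ)$ up to a negligible error. Now use \eqref{eq:square}.
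\end{proof}

\subsection{Closeness to the Manifold of Waves}
Put $\Delta_t=\bar d_t+|\cC_t|+Q_t$. By Lemma \ref{lem:energy} and the definition of $\tau$, for each $\delta>0$,
\begin{equation}\label{eq:typical}
\mathrm{Leb}\{t\le\tau:\Delta_t>\delta\}\le C_\delta\Lambda=o(T).
\end{equation}

\begin{lemma}\label{lem:close}
There are a constant $K'$ and an adapted, absolutely continuous process $X$ on $[0,\tau]$, with $|X|\le K'+1$, such that the following hold.
\begin{enumerate}
\item[(i)] For each fixed $M'$ and almost every $t\le\tau$,
\[
|u-U_{X_t}|\le(C\bar d_t+o(1))\,U\ \text{ on }[-M',R],\qquad|Z_t-e^{X_t}|\le C\Delta_t+o(1).
\]
\item[(ii)] Put $\rho=\hat u-U_X$ and $\|\rho\|_*^2=\int_{-D/2}^{x_1}e^{vx-x_+/2}\rho^2dx$. Then
\[
\int_0^\tau\big(\dot X^2+\|\rho\|_*^2\big)dt\le Cm/R^2 .
\]
\item[(iii)] If $\Lambda\le t\le\tau+2\Lambda$ and \eqref{eq:n1} holds up to time $t$, then $u(t)\ge u^\flat_{-K'}$.
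\end{enumerate}
\end{lemma}
\begin{proof}
By Corollary \ref{cor:dom}, $u\le U_{K'}$ on $[-D/2,R]$ for every large $K'$. We first work on an interval $[0,t']\subset[0,\tau]$ on which also
\begin{equation}\label{eq:boot}
u\ge U_{-K'}-o(1)\quad\text{on }[-D/2,0].
\end{equation}
In this proof, constants $C'$ may depend on $K'$, and constants $C$ may not.

\emph{Step 1: the front.} Choose $M$ so large that $f_N'\le0$ on the range of $\tilde u$ and of $U_b$ over $[-D/2,-M]$, for all $|b|\le K'+1$. Define $X$ by
\[
\int_{-M-1}^{-M}(\tilde u-U_X)\,dx=0 .
\]
Then $|X|\le K'+1$ and $|\dot X|\le C'd_t$. By \eqref{eq:w}, the function $y=e^{\lambda x}(\tilde u-U_X)$ solves
\[
y_{xx}+(\omega^2+\mathcal V)y=\partial_tw-F+Pw\quad\text{on }[-D/2,x_1],\qquad\mathcal V=\frac{n(\tilde u)-n(U_X)}{\tilde u-U_X}.
\]
The right side has $L^2$ norm at most $Cd_t$ there. We have $\mathcal V\le-1$ on $[-D/2,-M]$, and $|\mathcal V|\le C'e^{-0.8x}$ on $[-M-1,x_1]$.

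The function $y$ vanishes at some $x'\in[-M-1,-M]$, and is negligible at $-D/2$. Coercivity gives $\|y\|_{H^2(-D/2,x')}\le Cd_t$, and in particular $|y_x(x')|\le Cd_t$. Solving to the right from $x'$, Gronwall's inequality gives
\begin{equation}\label{eq:y}
|y(x)|\le C'(1+x_+)^{3/2}e^{\eps x}d_t\quad\text{on }[x',x_1].
\end{equation}
Insert this into the term $\mathcal Vy$ in the variation of constants formula. For $x\le R$ we get
\[
|y|\le\big(Cx_+^{3/2}+C'(1+x_+)\big)d_t .
\]
By \eqref{eq:g}, on $[-M',R]$ it follows that $|y|/W\le(CR^{3/2}+C'R)d_t/A\le C\bar d_t$ for large $N$. This is the first part of (i).

Since $e^{\lambda x}\rho=y+\chi\zeta$, \eqref{eq:y} gives $\|\rho\|_*^2\le C'd_t^2+e^{-R/3}(\zeta_t^*)^2$. This proves (ii) on $[0,t']$, with a constant $C'$.

\emph{Step 2: the leading edge.} On $[\ell,\infty)$ we have $\bar h\le C\bar h^2/N$. Hence
\[
Z=\frac1m\int_0^\ell\hat gw\,dx+O(\Delta_t)+o(1).
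\]
Put $V=w/\hat g$. By Step 1 and \eqref{eq:Wg}, both $|V(R)-e^X|$ and $m^{-1}\int_0^R\hat g^2|V-e^X|$ are at most $C\bar d_t+o(1)$. For $x>R$,
\[
(\hat g^2V_x)_x=\hat g\,\big(\partial_tw-F-\one_{x<x_1}e^{\lambda x}n(\tilde u)\big),
\]
and $\hat g^2V_x\to0$ at infinity. By \eqref{eq:decay}, $\hat g^2|V_x|\le C\|\hat g\|_{L^2(x,\infty)}(d_t+e^{-R/2})$. On $[R,\ell]$ we have $\int_x^\infty\hat g^2\le CR\,\hat g(x)^2\le Cme^{-2\eps x}$. Therefore
\[
\frac1m\int_R^\ell\hat g^2|V-V(R)|\,dx\le\frac{CR}m\int_R^\ell\hat g^2|V_x|\,dx\le\frac{CR^2}{\sqrt m}(d_t+e^{-R/2})\le C\bar d_t+o(1).
\]
Since $\int_0^\ell\hat g^2\sim m$, the second part of (i) follows.

\emph{Step 3: removing \eqref{eq:boot}.} Put $a=-\log K_1-2$. Since $Z\ge1/K_1$, (i) gives a $\delta>0$, independent of $K'$, such that $u(t)\ge U_a$ on $[a-M_0,R]$ for almost every $t\le t'$ with $\Delta_t\le\delta$. By \eqref{eq:typical} there is $j$, also independent of $K'$, such that every subinterval of $[0,t']$ of length $j\Lambda$ contains such a time. The same lower bound holds at time $0$.

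Each $t\in[\Lambda,t'+2\Lambda]$ therefore comes between $\Lambda$ and $(j+3)\Lambda$ after a time at which Lemma \ref{lem:bar}(ii) applies. Choose $K'\ge|a|+C^{(j+3)}$. Apply that lemma with $a$ replaced by $C^{(j+3)}-K'\le a$. The required bound on the longer interval $[C^{(j+3)}-K'-M_0,R]$ holds at the same times, because there $|y|\le C'd_t=o(1)$ on bounded sets. We obtain $u(t)\ge u^\flat_{-K'}$, and hence \eqref{eq:boot}, as long as \eqref{eq:n1} holds. For $t\le\Lambda$, \eqref{eq:boot} follows from Lemma \ref{lem:bar}(iii). Induction in steps of length $\Lambda$ shows that we may take $t'=\tau$, and proves (iii).
\end{proof}

Fix $a$ and $\delta>0$. By Lemma \ref{lem:wave} and \eqref{eq:h0}, there is $\ell_0$ such that $|h_a/h_0-e^{-a}|\le\delta$ on $[0,\ell-\ell_0]$. The rest of the line contributes at most $C_{\ell_0}Q$ to $\bar Z^a$ and to $Z$. With \eqref{eq:typical} and Lemma \ref{lem:close}(i), this gives
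\begin{equation}\label{eq:replace}
\frac1T\int_0^\tau\big(|Z_t^a-e^{X_t-a}|+|\bar Z_t^a-e^{X_t-a}|\big)dt=o(1).
\end{equation}

\subsection{It\^o Formula for the Phase}
\begin{thm}\label{thm:Ito}
Let $p_*=4C_*+4$. For each fixed $a$ there are martingales $\mathcal M$ and $\mathcal M'$, started at zero, such that uniformly in $t\le\tau$,
\begin{align}
e^{-Z_t^a}&=e^{-Z_0^a}+\frac1T\int_0^tZ_s^a\log Z_s^a\,e^{-Z_s^a}ds+\mathcal M_t+o(1),\label{eq:Ito}\\
e^{-p_*\bar Z_t^a}&\ge e^{-p_*\bar Z_0^a}+\int_0^t\Big(\frac{p_*}T\bar Z_s^a\log\bar Z_s^a+Q_s^a\Big)e^{-p_*\bar Z_s^a}ds+\mathcal M'_t+o(1).\label{eq:Ito2}
\end{align}
On $[0,\tau]$, the process $\bar Z^a$ is, up to $o(1)$, the sum of a process with total variation at most $C$ and a martingale with quadratic variation at most $C$.
\end{thm}
\begin{proof}
Let $\vartheta_*=\vartheta(x+D/2)\vartheta(x_1-x)$. For $p$ in the kernel of $\cD$, put
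\[
\fF_p(u)=\ip{\cD(\vartheta p)}{u}+\ip{\vartheta\vartheta_*p}{n(u)} .
\]
By \eqref{eq:Dh}, \eqref{eq:h0} and Lemma \ref{lem:point}, up to a negligible drift,
\begin{equation}\label{eq:dZ}
dZ^a=\Big(\frac1{2N}\ip{\vartheta h_a^2}{u}+\fF_{h_a^0}(\hat u)\Big)dt+\ip{\vartheta h_a}{d\mathsf M}.
\end{equation}
The martingale term has quadratic variation $N^{-1}\ip{\vartheta h_a^2}{u}\,dt$, again up to a negligible error.

On the whole line, $U''+vU'+U+n(U)=\nu\delta_\ell$. Translate this identity by $X$ and pair it with $\vartheta h_a^0$. Up to a negligible error, we get
\begin{equation}\label{eq:Wronsk}
\fF_{h_a^0}(U_X)=\nu h_a^0(\ell+X)=\frac{\kappa_v}{\kappa T}e^{\lambda(X-a)}S(a-X)=-\frac{(X-a)e^{X-a}+o(1)}{T}.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\mathcal R_t:=\int_0^t\big(\fF_{h_a^0}(\hat u)-\fF_{h_a^0}(U_X)\big)ds=o(1)\quad\text{uniformly in }t\le\tau .
\end{equation}

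Assume this for the moment, and apply It\^o's formula to $\exp(\mathcal R-Z^a)$. The It\^o correction cancels the first term of \eqref{eq:dZ}. Then \eqref{eq:Wronsk} and \eqref{eq:replace} give \eqref{eq:Ito}.

For $\bar Z^a$, the first term of \eqref{eq:dZ} is replaced by one of size at most $C_*Q^a$. Up to a negligible error, the quadratic variation has density between $Q^a/2$ and $Q^a$. Since $p_*^2/4-C_*p_*\ge4$, the same computation gives \eqref{eq:Ito2}. The last assertion follows from $Q^a\le CQ$.

It remains to prove \eqref{eq:claim}. We do so by writing the part that is linear in $\rho$ as a time derivative. Put
\[
\psi=-e^{vx}U',\qquad\psi^0=e^{\lambda x}(\lambda g-g'),
\]
and let $\psi_X$ and $\psi^0_X$ be their translates. Then $\cD\psi=-n'(U)\psi$ on $(-\infty,\ell)$, and $\cD\psi^0=0$. Decompose
\[
h_a^0=k_1(X)\psi_X^0+k_2(X)e^{\lambda x}S(x).
\]
Evaluating at $x=0$ gives $|k_1|+|k_1'|\le C/m$. The Wronskian of $e^{-\lambda x}h_a^0$ and $e^{-\lambda x}\psi_X^0$, evaluated at $\ell$, is $O(\sigma^2/m)$. The Wronskian of $S$ and $e^{-\lambda x}\psi^0_X$, evaluated at $0$, is of order one. Hence $|k_2|\le C/T$.

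By Lemma \ref{lem:close}(ii), the term with $k_2$ contributes to $\mathcal R_t$ at most
\[
\frac CT\int_0^\tau\|\rho\|_*\,dt\le C\Big(\frac m{TR^2}\Big)^{1/2}=\frac{C\sigma}R=o(1).
\]

For the term with $k_1$, put $J_X=\vartheta_*(\psi_X-\vartheta\psi_X^0)$. By \eqref{eq:Wg}, $J_X$ and $\partial_XJ_X$ are $O(e^{(\lambda-0.7)x})$ for $x\ge0$, and they are $O(e^{vx})$ for $x\le0$. On the support of $J_X$ we have $\partial_t\hat u=\hat u_{xx}+v\hat u_x+f_N(u)+z_1$. Subtracting the equation for $U_X$, we find, up to negligible errors,
\begin{align*}
\ip{J_X}{\partial_t\hat u}&=\ip{\cD J_X}{\rho}+\ip{J_X}{n(\hat u)-n(U_X)}\\
&=\ip{\vartheta_*\psi_X}{n(\hat u)-n(U_X)-n'(U_X)\rho}-\big(\fF_{\psi_X^0}(\hat u)-\fF_{\psi_X^0}(U_X)\big).
\end{align*}
The first term on the last line is $O(\|\rho\|_*^2)$. Also
\[
k_1\ip{J_X}{\partial_t\hat u}=\frac d{dt}\ip{k_1J_X}{\rho}+\dot X\,k_1\ip{J_X}{\partial_XU_X}-\dot X\ip{\partial_X(k_1J_X)}{\rho}.
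\]
The first two terms on the right are time derivatives of quantities of size $O(1/m)$. The third is $O(m^{-1}|\dot X|\,\|\rho\|_*)$. So the term with $k_1$ contributes at most
\[
\frac Cm+\frac Cm\int_0^\tau\big(\dot X^2+\|\rho\|_*^2\big)dt+o(1)\le\frac Cm+\frac C{R^2}+o(1).
\]
This proves \eqref{eq:claim}.
\end{proof}

\section{Fluctuations \& Speed of the Front}\label{sec:Long}
In this section constants no longer depend on the thresholds, unless this is stated. Limits are taken along an arbitrary sequence of admissible initial profiles, so they are uniform in the profile. We put $\xi^N_t=\log Z_{Tt}$.

\subsection{Proof of Theorem \ref{thm:A}}
We first show that the stopping time rarely intervenes.

\begin{lemma}\label{lem:exit}
There are $C,c>0$, depending only on $t_0$, such that $\limsup_N\pr(Z_\tau=K)\le CK^{-c}$ for all thresholds. Given $K$ and $\delta>0$, the other thresholds can be chosen so that $\limsup_N\pr(\tau<t_0T,\ Z_\tau\ne K)\le\delta$.
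\end{lemma}
\begin{proof}
By \eqref{eq:shift}, we may choose $a=\frac12\log K-C$ so that $Z_\tau=K$ implies $\bar Z^a_\tau\ge1$. Let $y_t=1-\exp(-p_*\bar Z^a_{Tt\wedge\tau})$. Then $y_0\le Ce^{-a/2}$. By \eqref{eq:Ito2} and Jensen's inequality,
\begin{equation}\label{eq:osg}
\E y_t\le y_0+o(1)+\int_0^t\Omega(\E y_s)\,ds,
\end{equation}
where $\Omega(y)=y\log(ep_*/y)$. Comparison with $\dot y=\Omega(y)$ gives $\limsup\E y_{t_0}\le C\exp(-ae^{-t_0}/2)$. This proves the first claim.

Next choose $a=C-\frac12\log K_1$, so that $Z_\tau=1/K_1$ implies $Z_\tau^a\le1$. Let $y_t=\exp(-Z^a_{Tt\wedge\tau})$. Since $u_0\ge u^\flat$, we have $y_0\le\exp(-ce^{-a})$. By \eqref{eq:Ito}, inequality \eqref{eq:osg} holds with a concave increasing $\Omega$ that is proportional to $y\log(1/y)\log\log(1/y)$ near zero. Since $\int_0dy/\Omega(y)=\infty$, Osgood's lemma shows that $\limsup_N\pr(Z_\tau=1/K_1)\to0$ as $K_1\to\infty$. This is uniform in the other thresholds.

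Taking $a=0$ in \eqref{eq:Ito2} gives $\limsup\E\int_0^\tau Q\le Ce^{p_*K}$. So we can choose $K_2$ by Markov's inequality. We then choose $K_3$ by Lemma \ref{lem:Gamma}, and apply Lemma \ref{lem:noise}.
\end{proof}

\begin{thm}\label{thm:conv}
There are deterministic sets $\cT_N\subset[0,t_0]$, with measure tending to $t_0$, such that the following holds for $t_i^N\in\cT_N$ with $t_i^N\to t_i$. The increments of $\xi^N$ between these times converge jointly in law to those of $\xi$. For each fixed $a$ and $M$, at these times and in probability,
\begin{equation}\label{eq:good}
Z^a-e^{\xi^N-a}\to0,\qquad\bar Z^a-e^{\xi^N-a}\to0,\qquad\sup_{[-M,R]}\frac{|u-U_{\xi^N}|}{U}\to0 .
\end{equation}
If $u_0=U$ or $u_0=u^\flat$, the increments starting from time zero also converge.
\end{thm}
\begin{proof}
By Lemma \ref{lem:exit}, $\sup_{t\le t_0}|\xi_t^N|$ is tight. By that lemma, \eqref{eq:typical}, \eqref{eq:replace} and Lemma \ref{lem:close}(i), the limits \eqref{eq:good} hold in $dt\times\pr$ measure, locally uniformly in $a$. A diagonal argument gives the sets $\cT_N$. If $u_0=U$ or $u_0=u^\flat$, the first limit in \eqref{eq:good} also holds at time zero.

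Let $\varphi_a(x)=\exp(-e^{x-a})$, and put $\mathsf z=e^{x-a}$. In \eqref{eq:gen}, substitute $s=e^y-1$ and integrate by parts. This gives
\[
\mathcal G\varphi_a(x)=\mathsf ze^{-\mathsf z}\Big(-\gamma+\int_0^\infty\Big(\frac1{1+s}-e^{-\mathsf zs}\Big)\frac{ds}s\Big)=\mathsf z\log\mathsf z\,e^{-\mathsf z}.
\]
Let $s<t$ lie in $\cT_N$, and let $\Phi$ be a random variable that is bounded by one and measurable at time $Ts$. By \eqref{eq:Ito} and Lemma \ref{lem:exit},
\begin{equation}\label{eq:mp}
\E\Big[\Phi\Big(\varphi(\xi_t^N)-\varphi(\xi_s^N)-\int_s^t\mathcal G\varphi(\xi^N_{s'})\,ds'\Big)\Big]\to0
\end{equation}
for $\varphi=\varphi_a$, uniformly in $s$, $t$ and $\Phi$.

Taking $a=-\log j$ for $j\ge1$, we obtain \eqref{eq:mp} for every polynomial in $\varphi_0$. Every $\varphi\in C_c^\infty(\R)$ is a limit of such polynomials in $C_b^2(\R)$, and $\mathcal G:C_b^2\to C_b$ is bounded. So \eqref{eq:mp} holds for these $\varphi$. By tightness it also holds for $\varphi(x)=e^{ikx}$, which is an eigenfunction of $\mathcal G$. Gronwall's inequality then gives
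\[
\E\big[\Phi e^{ik(\xi_t^N-\xi_s^N)}\big]-\E[\Phi]\,\E\big[e^{ik\xi_{t-s}}\big]\to0 .
\]
The joint convergence follows by induction.
\end{proof}

To deduce Theorem \ref{thm:A}, note that $Z(U)\to1$, so $\xi_0^N\to0$. By Lemma \ref{lem:point}, $\sup_{x\ge R}u\to0$ in probability. With \eqref{eq:good}, this shows that $u-\phi(\cdot-\xi^N)\to0$ uniformly on $[-M,\infty)$. Hence $Y_N(Tt)-vTt-\xi_t^N\to0$ in probability for $t\in\cT_N$.\qed

\subsection{Proof of Theorem \ref{thm:B}: Upper Bound}
We restart the process from an admissible profile after a time of about $t_0T$. The point is that the expected cost of a restart does not grow with $t_0$.

Fix $t_0\ge4$. Let $\mathsf t$ be independent of the noise and uniform on $[t_0-2,t_0-1]$. A \emph{cycle} starts from an admissible profile and ends at time $\varsigma=\min\{\tau,T\mathsf t+\Lambda\}$. Its \emph{displacement} $\Xi$ is the least integer $a\ge-\log K$ such that $u(\varsigma,\cdot+a)$ lies below an admissible profile. By Corollary \ref{cor:dom}, $\Xi\le C\log K$ always. By Lemma \ref{lem:exit}, we can choose the thresholds, with $K$ arbitrarily large, so that
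\begin{equation}\label{eq:fail}
\limsup_N\pr(\tau<t_0T)\le\frac1{\log K}\le\frac1{t_0}.
\end{equation}

We claim that on $\{\tau=t_0T\}$, outside an event of vanishing probability,
\begin{equation}\label{eq:Xi}
\Xi\le\xi^N_{\mathsf t}+C,
\end{equation}
with $C$ independent of $t_0$ and of the thresholds.

Put $a=\lceil\xi^N_{\mathsf t}\rceil+1$, which takes finitely many values. By the last assertion of Theorem \ref{thm:Ito} and Doob's inequality, the squared oscillations of $\bar Z^a$ over consecutive blocks of length $\Lambda$ have a sum with bounded mean, apart from a uniform $o(1)$ error in $\bar Z^a$. There are $T/\Lambda\to\infty$ blocks to choose from. So the oscillation of $\bar Z^a$ over $[T\mathsf t-\Lambda,T\mathsf t+\Lambda]$ tends to zero in probability.

By \eqref{eq:good}, it follows that $Z(u(t,\cdot+a))\le2$ on this interval. Lemma \ref{lem:point}, in the frame shifted by $a$, gives $u(t,\cdot+a)\le C(B+\varpi)$ on $[R/2,\infty)$ for $T\mathsf t\le t\le\varsigma$. Again by \eqref{eq:good}, $u(T\mathsf t)\le U_a$ on $[a-M_0,R]$. So Lemma \ref{lem:bar}(i) gives $u(\varsigma)\le U_{a+C}$ on $[a+C-D,R]$. As in Corollary \ref{cor:dom}, now with $K=2$, these bounds prove \eqref{eq:Xi}.

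Take $s_N\in\cT_N$ with $s_N\to0$. By Lemma \ref{lem:exit} with $t_0=1$, every limit in law of $(\xi^N_{s_N})_+$ has mean at most an absolute constant. By Theorem \ref{thm:conv}, $\xi^N_{\mathsf t}-\xi^N_{s_N}$ converges in law to $\xi_{\mathsf t}$. For large $K$, $\E\max\{\xi_{\mathsf t},-\log K\}\le\gamma t_0$. Together with \eqref{eq:fail}, \eqref{eq:Xi} and $|\Xi|\le C\log K$, this gives
\[
\E\,\Xi\le\gamma t_0+C,\qquad\E\,\varsigma\ge(t_0-4)T
\]
for large $N$ and all admissible profiles.

Now fix such an $N$. The profile $\one_{x\le0}$ lies below a translate of an admissible profile. Run successive cycles, raising the solution to a translated admissible profile at the end of each. The resulting process dominates $u$ stochastically. The durations and displacements are bounded. So, by the law of large numbers for martingales, the accumulated displacement $a(t)$ satisfies
\[
\limsup_{t\to\infty}\frac{a(t)}t\le\bar c:=\frac{\gamma t_0+C}{(t_0-4)T}\quad\text{almost surely.}
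\]
Within each cycle $Z\le K$, so the integral of the raised process against $e^{x-a(t)}$ is bounded by a constant depending on $N$. Hence $\int e^{x-c't}u(t,x)\,dx\to0$ in probability for every $c'>\bar c$. By Lemma \ref{lem:ext} in the appendix, $u(t+1,\cdot)$ vanishes on $[c't,\infty)$ with probability tending to one. Therefore $c_N\le v+\bar c$. Letting $N\to\infty$ and then $t_0\to\infty$ gives
\[
\limsup_N T(c_N-v)\le\gamma .
\]

\subsection{Proof of Theorem \ref{thm:B}: Lower Bound}
Start from $u^\flat$. We first bound the probability that the front falls far behind. For $\Lambda\le t\le2t_0T$, let $p_j(t)$ be the probability that there is no $a\in[-jK',0]$ with $u(t)\ge u_a^\flat$. Here $K'$ and $\tau$ correspond to the horizon $t_0=1$, with thresholds fixed so that $\pr(\tau=T)\ge1/2$. Thus $K'$ is an absolute constant.

By Lemmas \ref{lem:noise} and \ref{lem:close}(iii), $u\ge u^\flat_{-K'}$ throughout $[\Lambda,\tau+2\Lambda]$, with probability at least $1-N^{-10}$. Lower the solution to $u^\flat_{-K'}$ at time $\tau+\Lambda$. This gives
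\[
p_j(t)\le N^{-10}+\E\big[p_{j-1}(t-\tau-\Lambda);\ t\ge\tau+2\Lambda\big].
\]
By induction,
\begin{equation}\label{eq:tail}
p_j(t)\le jN^{-10}+e^{t/T}\Big(\frac{1+e^{-1}}2\Big)^j .
\end{equation}

Now take $t_0$ large, choose $t^N\in\cT_N$ with $t^N\to t_0$, and put $t_1=Tt^N+\Lambda$. Let $\Xi$ be the largest $a\in[-L^2,L^2]$ with $u(t_1)\ge u_a^\flat$. If there is none, we call this a \emph{failure} and put $\Xi=-L^2$. By \eqref{eq:tail}, failure has probability at most $N^{-9}$, and the negative parts of $\Xi$ are uniformly integrable in $N$.

By \eqref{eq:good} and Lemma \ref{lem:bar}(ii), $\Xi\ge\xi^N_{t^N}-C$ with probability tending to one. Also $\xi_0^N\ge-C$. So Theorem \ref{thm:conv} gives
\begin{equation}\label{eq:EXi}
\liminf_N\E\,\Xi\ge\gamma t_0-C,
\end{equation}
with $C$ independent of $t_0$.

Repeat this step $J=\lfloor N^{1/100}\rfloor$ times, lowering the solution to a translate of $u^\flat$ each time. Apart from failures, the displacements are independent copies of $\Xi$. By Hoeffding's inequality, for each $j\le J$ the following holds with probability at least $1-N^{-8}$: $u(jt_1)\ge u_a^\flat$ for some $a$ with $|a-j\,\E\,\Xi|\le L^4\sqrt J$.

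We now return to the original frame. Put
\[
t^*=Jt_1+2J^{2/3},\qquad x^*=J(vt_1+\E\,\Xi).
\]
Suppose only that $\int_{-1}^0u_0\ge N^{-1/10}$. By Lemma \ref{lem:fill} in the appendix, $u(J^{2/3})\ge u^\flat$ with probability at least $1-N^{-10}$. The preceding paragraph then produces translates of $u^\flat$ along $[0,x^*]$, with gaps of at most $N^{o(1)}\sqrt J$. By Lemma \ref{lem:fill}, the gaps fill within a further time $J^{2/3}$. Hence
\begin{equation}\label{eq:filled}
\pr\big(u(t^*,\cdot)\ge1-q\text{ on }[0,x^*]\big)\ge1-N^{-7}.
\end{equation}

To pass to infinite time we count the total reaction, which is nonnegative even when a failure occurs. Let $u_0$ be any profile with $1-u_0$ integrable at $-\infty$. Translate it so that $0$ is the largest $b$ with $\int_{b-1}^bu_0=N^{-1/10}$. Let $\varphi$ be a cutoff supported in $[0,x^*]$, equal to one on $[\sqrt{x^*},x^*-\sqrt{x^*}]$, with $\int|\varphi''|\le C/\sqrt{x^*}$. Since $f_N\ge0$ on $[0,1]$, \eqref{eq:filled} gives
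\[
\E\int_0^{t^*}\!\!\int f_N(u)\ \ge\ \E\ip\varphi{u(t^*)}-\ip\varphi{u_0}-\frac{Ct^*}{\sqrt{x^*}}\ \ge\ (1-N^{-c})\,x^* .
\]
Now start from $u_0=\one_{x\le0}$. By the Markov property,
\[
\liminf_{t\to\infty}\frac1t\,\E\int(u(t)-u_0)\,dx=\liminf_{t\to\infty}\frac1t\,\E\int_0^t\!\!\int f_N(u)\ge(1-N^{-c})\frac{x^*}{t^*}.
\]
We have $\int(u(t)-u_0)\le\int_0^\infty u(t)$. The latter integral is at most the positive part of the right edge of the support. It is also at most $1+\log_+\int e^xu(t)$, and $\E\int e^xu(t)\le e^{Ct}$. So $t^{-1}\int_0^\infty u(t)$ is uniformly integrable, and $c_N\ge(1-N^{-c})x^*/t^*$.

Up to a negligible error, this lower bound equals $v+\E\,\Xi/t_1$. By \eqref{eq:EXi}, $\liminf_NT(c_N-v)\ge\gamma-C/t_0$. Letting $t_0\to\infty$ completes the proof of Theorem \ref{thm:B}.\qed

\subsection{Evaluation Across the Transition}
\begin{proof}[Proof of Corollary \ref{cor:C}]
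For $(v,\tilde f)$ near $(2,f)$, continue the wave through its zeros, using the odd extension of $\tilde f$. Call the result $\tilde U$, normalized by $\tilde U(0)=\phi(0)$, and put $\tilde n(u)=\tilde f(u)-u$. The origin of the phase plane is a sink with eigenvalues near $-1$. So $(\tilde U,\tilde U')$ is Lipschitz in $(v,\tilde f)$, in the supremum norm with weight $e^{0.8x_+}$. Put
\[
\mathfrak r(v,\tilde f)=\frac{\int e^{\lambda x}\cos(\omega x)\,\tilde n(\tilde U)\,dx}{\int e^{\lambda x}S(x)\,\tilde n(\tilde U)\,dx}.
\]
This is Lipschitz in $v$, and integration by parts gives $\mathfrak r(2,f_N)=\beta_N$. If the two integrals are restricted to $x<\ell$, they equal $\sigma\cos\omega\ell$ and $\sigma S(\ell)$. Since $2-v=\omega^2+O(\eps^4)$, we obtain
\begin{equation}\label{eq:robin}
\omega\cot\omega\ell=\mathfrak r(v,f_N)+O(e^{-\ell/2})=\beta_N+O(\eps^2+e^{-\ell/2}).
\end{equation}

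We expand $\mathfrak r$ at $(2,f)$, where its numerator is $0$ and its denominator is $1$. Let $\mathcal L=\partial_x^2+2\partial_x+f'(\phi)$. To first order,
\[
\mathcal L(\tilde U-\phi)=\omega^2\phi'-(\tilde f-f)(\phi),\qquad e^{\lambda x}\cos\omega x=e^x\big(1-\tfrac12\omega^2(x+x^2)\big).
\]
Also $\mathcal L^*(e^{2x}\phi'+e^x)=e^x(f'(\phi)-1)$. Pairing this identity with $\tilde U-\phi$ gives
\begin{equation}\label{eq:expand}
\mathfrak r(v,\tilde f)=-\int e^{2x}\phi'\,(\tilde f-f)(\phi)\,dx+\mu_f\,\omega^2+O\big(\eps^4+\|\tilde f-f\|_{C^2}^2\big).
\end{equation}
For \eqref{eq:HR} we have $\phi=1/(1+e^x)$. The first term is then $(b_N-2)/4$, and $\mu_f=-\frac56-\frac12=-\frac43$.

\emph{(i)} By \eqref{eq:robin} and \eqref{eq:expand}, $\omega$ is real and $\omega(\ell+\mu_f+o(1))=\pi/2$. Hence $\sigma\sim\pi/(2\ell)$, $m\sim\ell/2$ and $T\sim2\ell^3/\pi^2$. By \eqref{eq:match2},
\[
\ell=L+2\log L+\log(\kappa/\pi)+o(1).
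\]
Adding $(\gamma+o(1))/T$ to $v$ has the same effect as adding $\gamma+o(1)$ to $\ell$. This gives (i).

\emph{(ii)} By \eqref{eq:robin}, $\eps\ell$ is bounded, and $\omega\ell=\theta(\beta_N\ell+O(1/\ell))$. Then
\[
\sigma\asymp\frac{1+|\beta_N|\ell}{\ell},\qquad T\sim\int_0^\ell S^2\asymp\ell^3 .
\]
So \eqref{eq:match2} gives $\ell=L_N+O(1)$. On any half-line $k\le C$, the derivative of $\theta(k)^2$ is $O(1/(1+k^2))$. Hence $\omega^2=\theta_N^2/L_N^2+O(L^{-3})$, and (ii) follows.

\emph{(iii)} By \eqref{eq:robin}, $\omega=i\eps$ with $\eps\sim\beta_N$. Hence $c_N^*>v>2$. Write $c_N^*=2\sqrt{1+\eps_*^2}$. Letting the speed increase to $c_N^*$ in \eqref{eq:robin}, with $N$ fixed, gives $\mathfrak r(c_N^*,f_N)=\eps_*$. Therefore
\[
\eps\coth\eps\ell=\eps_*+O(\eps_*^2-\eps^2)+O(e^{-\ell/2}).
\]
It follows that $\eps_*-\eps\sim2\eps e^{-2\eps\ell}=o(1/\ell)$, and $c_N^*-v\sim4\eps^2e^{-2\eps\ell}$.

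Also $\sigma\sim2\eps e^{-\eps\ell}$ and $m\sim1/(2\eps)$. So $1/T\sim8\eps^3e^{-2\eps\ell}=o(c_N^*-v)$. By \eqref{eq:match2}, $e^{(\lambda-\eps)\ell}\asymp N/\eps^2$, which gives $e^{2\eps\ell}\sim N^{2\eps/(\lambda-\eps)}\sim N^{\alpha_N-1}$. Since $\alpha_N-1\sim2\eps$, (iii) follows.
\end{proof}

\appendix
\section{Extinction \& Spreading}
The first lemma uses the Laplace functional method of Tribe \cite{Tr}. It is stated in the moving frame.

\begin{lemma}\label{lem:ext}
Fix $N$. As $\int e^xu_0\,dx\to0$, the probability that $u(1,\cdot)$ vanishes on $[0,\infty)$ tends to one.
\end{lemma}
\begin{proof}
The process $e^{-Ct}\int e^xu\,dx$ is a supermartingale, so $\sup_{t\le1}\int e^xu\,dx\to0$ in probability. By \eqref{eq:mom} and \eqref{eq:locmax}, with probability tending to one, $u\le1/2$ on $[1/2,1]\times[-2,\infty)$. Put
\[
\varphi(t,x)=\frac{CN\,\vartheta(x+2)}{1+\delta-t+x_-^2}.
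\]
If $C$ is large, then uniformly in $\delta\in(0,1)$,
\[
\varphi_t+\varphi_{xx}-v\varphi_x+\|f_N'\|_\infty\varphi\le\frac{\varphi^2}{4N}+C'N\one_{[-2,-1]}.
\]
Start at time $1/2$, and stop when $u$ exceeds $1/2$ somewhere on $[-2,\infty)$. By It\^o's formula, $e^{-\ip\varphi u}$ has drift at least $-C'N\int_{-2}^{-1}u$. So its stopped expectation at time $1$ tends to one, uniformly in $\delta$. As $\delta\to0$, $\ip{\varphi(1)}{u(1)}\to\infty$ unless $u(1,\cdot)=0$ on $[0,\infty)$. The lemma follows.
\end{proof}

The second lemma is stated in the original frame, for any initial profile.

\begin{lemma}\label{lem:fill}
There is $c>0$ such that the following holds with probability at least $1-N^{-10}$. Let $t,t',|b|\le\sqrt N$ and $t'\ge L^3$. If $\int_{b-1}^bu(t)\ge N^{-1/10}$, then $u(t+t',x)\ge1-q$ for $|x-b|\le ct'$.
\end{lemma}
\begin{proof}
We work on the event \eqref{eq:n1}, with $v=0$ in the definition of $z$. Take $t=b=0$ for simplicity. The function $p=u-z$ satisfies $p_t-p_{xx}\ge c_3u(1-u)-N^{-2/5}$ for some $c_3>0$. Put $k^2=c_3/8$. Comparison with the heat flow gives $p(L^2,x)\ge N^{-1/9}$ for $|x|\le L/k$.

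Restart the clock at time $L^2$, and put
\[
\varphi(t,x)=\big(1+N^{1/8}e^{-k^2t/2}\cosh kx\big)^{-1},\qquad q'=N^{-3/8}.
\]
Then $\varphi-q'<p$ initially and at $|x|=N$. Moreover
\[
\varphi_t-\varphi_{xx}=k^2\varphi(1-\varphi)\Big(\tfrac12-(1-2\varphi)\tanh^2kx+\cosh^{-2}kx\Big).
\]
At a first contact point of $\varphi-q'$ with $p$ we have $\varphi\ge q'/2$. If $\varphi\le4q'$, then $\cosh kx$ is large, so $\varphi_t-\varphi_{xx}\le-cq'$. If $\varphi>4q'$, then $u(1-u)\ge\frac12\varphi(1-\varphi+q'/2)$, while $\varphi_t-\varphi_{xx}\le2k^2\varphi(1-\varphi)$. In both cases $\varphi_t-\varphi_{xx}<p_t-p_{xx}$, which is impossible. So $p\ge\varphi-q'$, and the lemma follows.
\end{proof}

\end{document}
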